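\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbb D}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\jr}{\langle\rho\rangle}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\er}{\mathbf e}
\newcommand{\nn}{\mathbf n}
\newcommand{\eps}{\varepsilon}

\title{Finite time blow-up for the Navier-Stokes equations with Navier slip boundary conditions on domains of class $C^{1,1/2}$}
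\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Navier-Stokes equations without external force on a bounded domain of $\R^n$, with Navier's slip condition without friction. We prove that, in every sufficiently large dimension, there is a domain of class $C^{1,1/2}$ on which a smooth, compactly supported initial velocity blows up in finite time. The domain is of class $C^\infty$ except at one point, and it is an arbitrarily small $C^{1,1/2}$ perturbation of a smooth domain. We first obtain estimates for the Stokes semi-group that are uniform in the dimension. We use them to construct an anisotropic friction on a flat wall under which the strain at each scale is essentially the square of the strain at the preceding scale. We then produce this friction by corrugating the wall. No numerical computation is used.
\end{abstract}

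\tableofcontents

\section{Introduction}
Let $\Omega$ be a bounded domain of $\R^n$ with boundary $\Gamma$ and unit normal $\nn$. We study the Navier-Stokes problem without external force
\begin{equation}\label{ns}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla\pi=0,\quad \dv u=0\quad\text{in }\Omega\times(0,T),\qquad u(0)=u^0,
\end{equation}
with the slip condition of Navier \cite{Navier}
\begin{equation}\label{slip}
u\cdot\nn=0,\qquad[\D u\,\nn]_\tau=0\qquad\text{on }\Gamma\times(0,T),
\end{equation}
where $\D u=\frac12(\nabla u+\nabla u^T)$. On a flat wall, \eqref{slip} coincides with the Navier-type condition, which is written in terms of the vorticity. On a curved wall the two conditions differ by a curvature term.

The semi-group theory of the Stokes operator provides strong solutions of such problems for a short time. The main question it leaves open is whether these solutions exist for all time. Our goal is to give a negative answer, in large dimension, for a domain whose normal is H\"older continuous.

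We put $n=N+2$ and write $x=(y_1,y_2,z)$ with $z\in\R^N$. The construction starts from any domain $\Omega_0$ with the following property, for instance a convex body of revolution with a flat face.

\medskip
\noindent\textbf{Condition S}: $\Omega_0$ is bounded, of class $C^\infty$, invariant under $y_1\mapsto-y_1$ and under the action of $O(N)$ on $z$, and equal to $\{y_2>0\}$ near the origin.

\subsection{Strong solutions and blow-up.}
Let $V=\{v\in H^1(\Omega);\ \dv v=0,\ v\cdot\nn=0\}$. We call $u$ a \emph{strong solution} on $[0,T']$ if $u\in L^\infty(0,T';V\cap L^\infty(\Omega))$, $\partial_tu\in L^\infty(0,T';L^2(\Omega))$, $u(0)=u^0$ and, for almost all $t$,
\begin{equation}\label{weak}
\forall\,v\in V,\qquad\int_\Omega\big(\partial_tu\cdot v+2\,\D u:\D v-u\otimes u:\nabla v\big)\,dx=0.
\end{equation}
By Gronwall's lemma there is at most one such solution.

\begin{theo}\label{main}
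There exists $n_0$ with the following property. Let $n\ge n_0$, let $\Omega_0\subset\R^n$ satisfy Condition S, and let $\eps_0>0$. Then there exist a bounded domain $\Omega$, a divergence free field $u^0\in C_c^\infty(\Omega)$ and a time $0<T<\infty$ such that:

\noindent\textbf{(i)} $\Gamma$ is of class $C^{1,1/2}$, and of class $C^\infty$ outside the origin. It coincides with $\partial\Omega_0$ outside the ball $B(0,\eps_0)$, and it is obtained by replacing the flat part of $\partial\Omega_0$ by a graph of $C^{1,1/2}$ norm at most $\eps_0$.

\noindent\textbf{(ii)} Problem \eqref{ns}, \eqref{slip} has a strong solution $u$ on $[0,T']$ for every $T'<T$, and $|u(x,t)|\le C/|x|$ on $\Omega\times[0,T)$.

\noindent\textbf{(iii)} For every $n<p\le\infty$,
\[
\limsup_{t\uparrow T}\|u(t)\|_{L^p(\Omega)}=\infty .
\]
\end{theo}

\begin{rmk}
The dimension $n_0$ is not computed, and it is very large. The theorem says nothing about $n=3$, about smooth domains, or about the Navier-type condition. The exponent $1/2$ is the limit of the method: a corrugation of wavelength $\delta$ and height $\delta^{1+\gamma}$ acts as a friction of size $\delta^{2\gamma-1}$, which disappears at small scales if $\gamma>1/2$.
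\end{rmk}

\subsection{Known results.}
Concerning the \textit{linear theory}, Al Baba, Amrouche and Escobedo \cite{AAE} proved analyticity and maximal regularity for the Navier-type condition on $C^{2,1}$ domains of $\R^3$. Mitrea and Monniaux \cite{MM} treated Lipschitz domains for a restricted range of exponents. For the condition \eqref{slip}, maximal regularity on smooth domains of any dimension is proved in \cite{Shimada,BKP}, and the stationary theory on $C^{1,1}$ domains in \cite{AACG}.

Concerning \textit{singularities}, blow-up in $\R^3$ with a smooth external force was obtained by OpenAI \cite{OpenAI}; see Lei and Ren \cite{LR1,LR2} for a simplified proof and for Gevrey forces. According to \cite{LR2}, Alp\"oge and Buckmaster have announced a blow-up without force, based on a discretely self-similar profile whose numerical certificate is still to be released. Our proof is independent of these works. For slip conditions on \textit{singular domains}, global regularity of axisymmetric flows with small swirl outside a cone is proved in \cite{Li1,Li2}, and \cite{Li1} gives unbounded forced flows in cusps. We know of no published example of blow-up without force in a bounded domain of class $C^1$.

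\subsection{The mechanism.}
Let $s=|z|^2/2N$. For large $N$, the Laplacian in $z$ acts on radial functions nearly as $\partial_s$, so that information travels towards $z=0$. A radial force of size $N^{-1/2}$ acts over a distance of order $N^{1/2}$, and it therefore creates a pressure of order one.

We place oblique corrugations on a thin ring of the wall. They deflect a weak flow along $y_1$ into the radial direction, and this produces a much stronger eddy. The ring is designed so that the eddy creates no strain at the origin at the linear level, while its Reynolds stress creates a positive one. With rings at the scales $\lambda^{-j}$, the normalized strains satisfy roughly $a_{j+1}=c\,a_j^2$. Below a threshold $a_j$ tends to zero and the velocity is bounded. We choose $u^0$ so as to drive $a_1$ across this threshold.

Several ideas come from earlier work. The friction produced by corrugations of height $\delta^{3/2}$ was identified by Casado-D\'iaz, Luna-Laynez and Su\'arez-Grau \cite{CLS}; see also \cite{BFN}. The variable $s$ is borrowed from Perelman \cite[Section 6]{Perelman}. Blow-up through a chain of designed quadratic interactions is Tao's idea \cite{Tao}. The generation of a large scale flow by a Reynolds stress is also used in \cite{CP}. That elliptic systems can lose all pointwise control goes back to De Giorgi \cite{DG}.

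\subsection{Plan of the paper.}
Section \ref{prelim} contains the functional framework and the estimates that are uniform in the dimension. In Section \ref{ring} we study the Stokes problem with friction on one ring, and in Section \ref{chain} the nonlinear problem with a sequence of rings. In Section \ref{ribs} we replace the friction by corrugations. Theorem \ref{main} is proved in Section \ref{final}.

\section{Notations and preliminary results}\label{prelim}
\subsection{Functional framework}
We write $y=(y_1,y_2)$ and
\[
s=\frac{|z|^2}{2N},\qquad \er=\frac z{|z|},\qquad \rho=(|y|^2+s)^{1/2},\qquad \jr=(1+\rho^2)^{1/2},\qquad d=N^{-1/20}.
\]
The surface measure on $\{y_2=0\}$ is denoted by $\cH$. Fields on $\{y_2>0\}$ are extended to $\R^n$ by reflection. A field on $\R^n$ is \emph{symmetric} if it is equivariant under $O(N)$ and under the reflections of $y_1$ and of $y_2$. It then has the form
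\[
u=(U,\,N^{-1/2}w\,\er),
\]
where $U\in\R^2$ and $w\in\R$ depend on $(y,s)$, and $U_1$ is odd in $y_1$. We put $\cD w=N^{-1/2}\dv_z(w\er)$ and $\cD_2w=N^{-1}\dv_z\dv_z(w\,\er\otimes\er)$. If $\dv u=\dv_yU+\cD w=0$, then
\begin{equation}\label{inc}
w(y,s)=-\sqrt{2s}\int_0^1N\vartheta^{N-1}\dv_yU(y,\vartheta^2s)\,d\vartheta .
\end{equation}

Five parameters are chosen in this order: $M$ large, $\eps$ small, $R$ small, $\lambda$ large, $N$ large. In Sections \ref{prelim}--\ref{chain} the symbols $\lesssim$ and $O(\cdot)$ involve absolute constants. The constants $C_\eps$, $C_R$, $C_\lambda$ depend on the parameters up to the one indicated. Finally, $o(1)$ tends to zero as $N\to\infty$, the other parameters being fixed.

We use the weights
\begin{gather*}
\zeta(s)=\min(1,s^{-1/d}),\qquad\theta(s)=\sup_{k\ge0}\big(|\lambda^{-2k}s-1|+d\big)^{-1/8},\\
Q=\theta^3\Big(\frac{\sqrt s}{\jr}\Big)^{1/4}\Big(1+\frac{\sqrt s}{|y_2|+\sqrt{ds}}\Big)^{1/4}.
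\end{gather*}
Notice that $\theta\ge1/2$ and $Q\lesssim d^{-1/2}$. Let $a\ge0$ and $\omega=\zeta\jr^{-a}$. For a time dependent symmetric field, $\|u\|_{a,\zeta}$ is the least $K$ such that, at all points and times, and for $|y'|\le\jr/2$,
\[
|U|\le K\omega,\qquad|w|\le K\omega Q,\qquad|U(y+y',s)-U(y,s)|\le K\omega\,\theta\,\Big(\frac{|y'|}{\jr}\Big)^{1/4}.
\]
We write $\|u\|_a$ when $\zeta$ is replaced by $1$. Lebesgue norms are always written $\|\cdot\|_{L^p}$.

\subsection{The heat semi-group in large dimension}
Let $\xi=(\xi',\xi'')$ be a standard Gaussian vector in $\R^2\times\R^N$. Put $x_\sigma=x+\sqrt{2\sigma}\,\xi$, and let $s_\sigma$ be the value of $s$ at $x_\sigma$, so that $e^{\sigma\Delta}\phi(x)=\E\,\phi(x_\sigma)$. A positive function $\omega(y,s)$ is \emph{tempered} if
\[
\omega(y',s')\lesssim\max(s/s',s'/s)^{b}\,(1+|y-y'|/\sqrt s)^{C}\,\omega(y,s)
\]
with $b\lesssim N^{1/4}$ and $C\lesssim1$. The functions $s$, $\jr$, $\zeta$, $\theta$ and their powers are tempered. For a weight $\omega$ we write $\omega_\sigma=\omega(y,s+\sigma)$. We also put
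\[
\kappa=(s+\sigma)^{-1/2}+(N\sigma)^{-1/2}.
\]

\begin{lemma}\label{gauss}
\textbf{(i)} If $\omega$ is tempered, then $(\E\,\omega(x_\sigma)^p)^{1/p}\lesssim\omega_\sigma$ for $p\le100$. Moreover $|s_\sigma-s-\sigma|\le N^{-1/3}(s+\sigma)$ outside an event of probability $\lesssim e^{-cN^{1/3}}$.

\noindent\textbf{(ii)} For a function $\phi(y,s)$,
\begin{gather*}
e^{\sigma\Delta}\cD\phi=\E[Z\phi(x_\sigma)],\qquad e^{\sigma\Delta}\cD_2\phi=\E\Big[\Big(Z^2-\frac1{2N\sigma}\Big)\phi(x_\sigma)\Big],\\
Z=\frac1{\sqrt{2s_\sigma}}\Big(\frac{|\xi''|^2}N+\sqrt{\frac s{N\sigma}}\;\xi''\cdot\er\Big).
\end{gather*}
Thus $\cD$ and $\cD_2$ cost factors $\kappa$ and $\kappa^2$ in $L^p$ of the probability space. Each further derivative in a fixed direction costs $\sigma^{-1/2}$.

\noindent\textbf{(iii)} Let $K(\sigma,s')$ vanish unless $\frac12\le s'\le2$, be bounded by $d^{-4}$, and be $d^{-4}$-Lipschitz in $\sigma\in\R$. Then, for $s\le2$,
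\[
\int_0^\infty\E\,K(\sigma,s_\sigma)\,d\sigma=\int_s^\infty K(s'-s,s')\,ds'+o(1).
\]
\end{lemma}
\begin{proof}
Let $Y=s_\sigma/(s+\sigma)$, $p_0=s/(s+\sigma)$ and $a=2t/N>-1$. By the concavity of the logarithm,
\[
\E e^{-tY}=\big(1+a(1-p_0)\big)^{-N/2}\exp\Big(\frac{-tp_0}{1+a(1-p_0)}\Big)\le(1+a)^{-N/2}.
\]
Hence $\E Y^{\pm b}\lesssim1$ for $0\le b\le\sqrt N$, and Chernoff's bound completes (i). Part (ii) is Gaussian integration by parts. For (iii), we use (i) to replace the first argument of $K$ by $s_\sigma-s$. We then apply Newton's formula for radial functions,
\[
\int_0^\infty\E\,\phi(s_\sigma)\,d\sigma=\frac N{N-2}\int_0^\infty\min(1,s'/s)^{N/2-1}\phi(s')\,ds'.\qedhere
\]
\end{proof}

\subsection{Estimates for the Stokes semi-group}
Let $\mathbb P$ be the Helmholtz projection of $\R^n$. All forces are extended by zero to $t<0$. For a symmetric force $f=(f_y,f_z)$ we put
\[
\cS f(t)=\int_0^\infty\mathbb Pe^{\tau\Delta}f(t-\tau)\,d\tau,\qquad \mathbb Pe^{\tau\Delta}f=e^{\tau\Delta}f+\int_\tau^\infty\nabla e^{\sigma\Delta}\dv f\,d\sigma .
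\]
Then $\cS f=(U,N^{-1/2}w\er)$, where $U=\int_0^\infty U^\sigma d\sigma$ and
\begin{equation}\label{Usig}
U^\sigma(t)=e^{\sigma\Delta}f_y(t-\sigma)+\int_0^\sigma\nabla_ye^{\sigma\Delta}\dv f(t-\tau)\,d\tau .
\end{equation}
For $0<\ell\le1/4$, the \emph{strain} of $\cS f$ at scale $\ell$ is the function of $(s,t)$
\[
S_\ell=\int_{\ell^2}^\infty\partial_1U^\sigma_1\big|_{y=0}\,d\sigma .
\]
We say that $\Pi(\sigma,y,s)$, tempered in $s$, is a \emph{majorant} of $f$ if, at all times and for $k\le6$,
\[
|\partial^ke^{\sigma\Delta}\dv f|\lesssim\sigma^{-k/2}\Pi,\qquad|\partial_y^ke^{\sigma\Delta}f_y|\lesssim\sigma^{(1-k)/2}\Pi,\qquad|e^{\sigma\Delta}f_z|\lesssim\sigma^{1/2}\Pi .
\]
Here $\partial^k$ stands for $k$ derivatives in fixed directions.

\begin{lemma}\label{maj}
Let $\Pi$ be a majorant of $f$. Then, for $k\le5$,
\begin{equation}\label{majUw}
|\partial_y^kU^\sigma|\lesssim\sigma^{(1-k)/2}\Pi,\qquad|w|\lesssim\int_0^\infty\min(\sqrt s,\sqrt{N\sigma})\,\Pi\,d\sigma .
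\end{equation}
If $y_2=0$ and $|y_1|\le\ell$, and if $\Pi$ is replaced by its supremum over this segment, then
\begin{equation}\label{taylor}
|S_\ell|\lesssim\int_{\ell^2}^\infty\Pi\,d\sigma,\qquad|U_1-y_1S_\ell|\lesssim\int_0^{\ell^2}\sqrt\sigma\,\Pi\,d\sigma+\ell^3\int_{\ell^2}^\infty\frac\Pi\sigma\,d\sigma .
\end{equation}
\end{lemma}
\begin{proof}
The first estimate follows from \eqref{Usig}, and \eqref{taylor} follows because $U_1^\sigma$ is odd in $y_1$.

To estimate $w$ at a given point, we split the integral defining $\cS f$ at $\tau=s/N$. The part $\tau\ge s/N$ is divergence free, and its $y$ component only involves $\sigma\ge s/N$. By \eqref{inc}, it contributes $\lesssim\sqrt s\int_{s/N}^\infty\Pi\,d\sigma$. The part $\tau\le s/N$ is estimated directly by
\[
\sqrt N\int_0^{s/N}\Big(\sqrt\tau\,\Pi(\tau)+\int_\tau^\infty\sigma^{-1/2}\Pi\,d\sigma\Big)d\tau\lesssim\int_0^\infty\min(\sqrt s,\sqrt{N\sigma})\,\Pi\,d\sigma.\qedhere
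\]
\end{proof}

We put $\cB(u,u')=-\frac12\cS\dv(u\otimes u'+u'\otimes u)$.

\begin{lemma}\label{bil}
\textbf{(i)} $\|\cB(u,u')\|_{2,\zeta}\lesssim\|u\|_{2,\zeta}\|u'\|_1$.

\noindent Let $K=\|u\|_{2,\zeta}\|u'\|_0$, and let $U$, $w$, $S_\ell$ refer to $\cB(u,u')$.

\noindent\textbf{(ii)} If $|s-1|\le d$, then $|U|+N^{-1/2}|w|\le o(1)K$.

\noindent\textbf{(iii)} If $y_2=0$, $|y_1|\le\ell$ and $s\le2\ell^2$, then
\[
|S_\ell|\lesssim K(1+N^{-1/4}|\log\ell|),\qquad|U_1-y_1S_\ell|\lesssim K(\ell^{5/4}+N^{-1/4}\ell).
\]
Parts (i) and (iii) also hold with $\zeta$ replaced by $1$.
\end{lemma}
\begin{proof}
Let $b\in\{0,1\}$ and $\|u\|_{2,\zeta}=\|u'\|_b=1$. To lighten the notation we write the terms for $u'=u$. For $f=\dv(u\otimes u)$ we have
\begin{gather*}
f_y=\dv_y(U\otimes U)+\cD(wU),\qquad \dv f=\partial_i\partial_j(U_iU_j)+2\partial_i\cD(wU_i)+\cD_2(w^2),\\
\sqrt N f_z=\dv_y(Uw)\,\er+N^{-1/2}\dv_z(w^2\er\otimes\er).
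\end{gather*}
Put $\mu=\sigma/(s+\sigma)$ and $\nu=\sigma/\jr_\sigma^2$. The term $U\otimes U$ always carries a derivative in $y$. We may therefore subtract its value at $y$, and we gain the factor $\theta_\sigma\nu^{1/8}$.

The last factor of $Q(x_\sigma)$ has $L^3$ norm $\lesssim\mu^{-1/8}$, by integration in $\xi'_2$. Using also $Q\lesssim d^{-1/2}$, we see that each factor $w$, together with its operator $\cD$, costs
\[
\sigma^{-1/2}\big(\mu^{1/4}\nu^{1/8}\theta_\sigma^3+N^{-1/4}\big).
\]
So Lemma \ref{gauss} gives the majorant
\begin{equation}\label{Pi}
\Pi=\frac{\zeta_\sigma}{\sigma\jr_\sigma^{2+b}}\Big[\nu^{1/8}\big(\theta_\sigma+\mu^{1/2}\theta_\sigma^6\big)+N^{-1/4}\Big].
\end{equation}

The function $\theta^6$ has bounded averages on dyadic intervals, which controls the range $\sigma\ge s$. For the range $\sigma\le s$ we use
\[
\int_0^1\!r^{a-1}\big(\theta(s+sr)+r^{1/2}\theta(s+sr)^6\big)dr\lesssim\begin{cases}\theta(s),&a=1/8,\\1,&a\ge1/2.\end{cases}
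\]
Since $\zeta_\sigma\le\zeta$, we obtain
\begin{gather*}
\int_0^\infty\sigma^{1/2}\Pi\,d\sigma\lesssim\zeta\jr^{-1-b},\qquad\int_0^\infty\sigma^{3/8}\Pi\,d\sigma\lesssim\zeta\jr^{-5/4-b},\\
\int_0^\infty\min(\sqrt s,\sqrt{N\sigma})\,\Pi\,d\sigma\lesssim\zeta\sqrt s\,\jr^{-2-b}\Big(\theta+N^{-1/4}\log\frac{N\jr^2}s\Big).
\end{gather*}
By \eqref{majUw} and $\min(\sqrt\sigma,|y'|)\le\sigma^{3/8}|y'|^{1/4}$, this gives $\|\cB(u,u')\|_{1+b,\zeta}\lesssim1$. Part (i) is the case $b=1$.

Now let $b=0$. If $|s-1|\le d$, the factor $\zeta_\sigma$ confines the integrals to $\sigma\lesssim d$. Hence $|U|\lesssim d^{3/8}$, while $|w|\lesssim d^{-1/2}$, and (ii) follows. If $s\le2\ell^2$, then $\Pi\lesssim\sigma^{-7/8}+N^{-1/4}\sigma^{-1}$ for $\sigma\le1/4$, and $\int_{1/4}^\infty\Pi\,d\sigma\lesssim1$. So (iii) follows from \eqref{taylor}.
\end{proof}

\section{The Stokes problem with friction on a ring}\label{ring}
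\subsection{The friction tensor}
Fix $\chi\in C_c^\infty(-1,1)$ with $\int\chi^2=1$, and let $\chi_d(s)=d^{-1}\chi((s-1)/d)^2$. Let $G_\sigma$ be the heat kernel on $\R$. We choose $c_1,c_2,c_3$ with $\max|c_i|=1$ such that the even function $h(r)=\sum_{i=1}^3c_i\,\chi(4(|r|-i))^2$ satisfies
\begin{equation}\label{mom}
\int G_1''(\eps r)h(r)\,dr=\int G_1^{(4)}(\eps r)h(r)\,dr=0 .
\end{equation}
This is possible since there are two equations for three unknowns. The first one implies $\int h=O(\eps^2)$. We put
\[
a_*=\frac{R^2}{\lambda^2},\qquad\gamma=\frac R{\eps a_*}\,\chi_d(s)\,\frac{h(y_1/\eps)}{y_1},\qquad \mathbf k=e_1+\sgn(\gamma)\,\er,\qquad\cA=\frac{|\gamma|}{2\sqrt N}\,\mathbf k\otimes\mathbf k .
\]
The tensor $\cA\ge0$ is supported in the ring
\[
P=\{y_2=0,\ |y_1|\le4\eps,\ |s-1|\le d\}.
\]
After reflection, a friction $\cA$ on the flat wall is the force $-2\cA u\,\cH$. In terms of $\phi=u\cdot\mathbf k=U_1+N^{-1/2}\sgn(\gamma)w$, this force is
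\[
f[\phi]=-N^{-1/2}\phi\,\big(\gamma\,\er+|\gamma|\,e_1\big)\cH .
\]
We call its two terms the \emph{radial} and the \emph{tangential} part. We write
\[
L[\phi]=\cS f[\phi],\qquad|\phi|_P=\frac1{4\eps a_*}\sup|\phi|,
\]
the supremum being taken over $P$ and over time. Below, $\phi$ is bounded and odd in $y_1$.

\subsection{The linear response}
\begin{lemma}\label{lin}
\textbf{(i)} $\|L[\phi]\|_{2,\zeta}\le C_\eps R|\phi|_P$. The tangential part contributes only $o(1)|\phi|_P$.

\noindent\textbf{(ii)} Let $\phi=a_*a(s,t)y_1+\psi$, $\alpha=\sup|a|$ and $\beta=|\psi|_P$. If $y_2=0$, $|y_1|\le\ell\le1/\lambda$ and $s\le2\ell^2$, then $L[\phi]$ satisfies
\[
|S_\ell|+\ell^{-3}|U_1-y_1S_\ell|\le C_R\big(\ell^2\alpha+\beta\big)+o(1)|\phi|_P .
\]

\noindent\textbf{(iii)} Suppose that $\phi=\phi^1+\phi^2+\mathbf k\cdot L[\phi]$ on $P$, that $\phi^1$ is bounded by $K_1$ in $C^{1/4}$ with respect to $y_1$, and that $|\phi^2|\le K_2$. Then $|\phi-\phi^1|\le o(1)K_1+C_\lambda K_2$ on $P$.
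\end{lemma}
\begin{proof}
\textbf{(i)} We have $|\gamma\phi|\lesssim R\eps^{-1}d^{-1}|\phi|_P$. The indicator function of $|s-1|\le d$ is dominated by the tempered function $\min(s,1/s)^{3/d}$. Putting $X_d(s)=d^{-1}\min(s,1/s)^{2/d}$, we obtain the majorant
\begin{equation}\label{PiL}
\Pi=R\eps^{-1}|\phi|_P\;\sigma^{-1/2}e^{-y_2^2/8\sigma}\jr_\sigma^{-4}\,\kappa\,X_d(s+\sigma).
\end{equation}
For the tangential part, $\kappa$ may be replaced by $(N\sigma)^{-1/2}$. This term of $\kappa$ contributes at most a factor $N^{-1/2}d^{-2}\log N=o(1)$ to the norm. For the other term we use
\[
\int_0^\infty\sigma^{-a}X_d(s+\sigma)\,d\sigma\lesssim(|s-1|+d)^{-a}\zeta(s),\qquad0\le a\le1/2 .
\]
The value $a=0$ bounds $U$, and $a=1/8$ bounds its H\"older quotient. For $w$ and $s\ge1/2$, the value $a=1/2$ gives the factor $\theta^4\le d^{-1/8}\theta^3$. The value $a=3/8$ gives $|y_2|^{-1/4}\theta^3$, because $\sigma^{-1/8}e^{-y_2^2/8\sigma}\lesssim|y_2|^{-1/4}$. For $s\le1/2$ we get the factor $\sqrt s$. These bounds are the ones required by $Q$.

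\noindent\textbf{(ii)} For $s\le2\ell^2$ and $\sigma\le1/8$, the factor $X_d(s+\sigma)$ is at most $o(1)\max(\ell^2,\sigma)^{10}$. Thus \eqref{taylor} gives the result for $\psi$ and for the tangential part.

For the radial part of $f[a_*ay_1]$, formula \eqref{Usig} shows that $U_1^\sigma$ on $\{y_2=0\}$ is the product of
\[
G_\sigma(0)\int G_\sigma'(y_1-\eps r)h(r)\,dr
\]
and a function of $(\sigma,s,t)$ that is $\lesssim R\alpha\sigma\kappa X_d(s+\sigma)$. By \eqref{mom}, the first and third derivatives of this expression at $y_1=0$ vanish when $\sigma=1$. Since $\int|\sigma-1|X_d(s+\sigma)\,d\sigma\lesssim s+d$, Taylor's formula of order five gives the result.

\noindent\textbf{(iii)} Let $\mathcal K\phi=\mathbf k\cdot L[\phi]$ on $P$. We have $|\gamma|\le g_0/d$, where $g_0$ is independent of $N$. Let $K_0\ge1$ be independent of $N$, and suppose that $|\phi|\le s^{-K_0/d}$. This weight is tempered for large $N$, so that $g_0d^{-1}\sigma^{-1/2}\kappa\,(s+\sigma)^{-K_0/d}$ is a majorant. By \eqref{majUw},
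\[
|\mathcal K\phi|\lesssim\big(g_0/K_0+o(1)\big)s^{-K_0/d}\qquad\text{on }P.
\]
We take for $K_0$ a large multiple of $g_0$. Then $\mathcal K$ is a contraction in this weighted norm. The weight varies on $P$ by a factor at most $e^{3K_0}$, so $(I-\mathcal K)^{-1}$ is bounded by $C_\lambda$ in the supremum norm.

Since $\phi-\phi^1=(I-\mathcal K)^{-1}(\mathcal K\phi^1+\phi^2)$, it remains to estimate $\mathcal K\phi^1$. The tangential part and the term $N^{-1/2}w$ are $o(1)K_1$. In the radial part, $U_1^\sigma$ contains a derivative $\partial_1$, and $\gamma\phi^1$ is H\"older continuous in $y_1$. We gain a factor $\sigma^{1/8}$, and this part is at most
\[
C_\lambda K_1\int_0^\infty\sigma^{1/8}\kappa X_d(s+\sigma)\,d\sigma\le C_\lambda d^{1/8}K_1 .\qedhere
\]
\end{proof}

\subsection{The quadratic response}
Let $|a(s,t)|\le2M$. We denote by $L^\flat=(U^\flat,N^{-1/2}w^\flat\er)$ the image under $\cS$ of the force
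\[
-N^{-1/2}a(s,t)\chi_d(s)\,H\,\er,\qquad H=\eps^{-1}h(y_1/\eps)\,\cH .
\]
Thus $RL^\flat$ is the radial part of $L[a_*ay_1]$. We put
\begin{equation}\label{q}
q(t)=\frac1{16\pi}\int_{t-1}^t\int_{1/2}^2\int_{\R^2}w^\flat(y,s,t')^2\,dy\,ds\,dt'\ \ge0 .
\end{equation}

\begin{lemma}\label{rect}
\textbf{(i)} $|q'|\lesssim M^2$.

\noindent\textbf{(ii)} For $s\le2\lambda^{-2}$, the strain $S_{1/\lambda}$ of $\cB(L^\flat,L^\flat)$ equals $q(t)+O(\eps M^2)$.

\noindent\textbf{(iii)} There is an absolute constant $c_0>0$ such that, if $a\ge m\ge1$ for $|s-1|\le d$ and all times in $[t-2,t]$, then $q(t)\ge c_0m^2$.
\end{lemma}
\begin{proof}
Since $h$ is even and $\int h=O(\eps^2)$, we have $|\partial^k_ye^{\sigma\Delta_y}H|\lesssim\sigma^{-k/2}g_\sigma$ for $\sigma\le2$, where
\[
g_\sigma=\frac{\eps^2}{\sigma^{1/2}(\eps^2+\sigma)^{3/2}}\exp\Big(-\frac{cy_2^2}\sigma-\frac{cy_1^2}{\eps^2+\sigma}\Big),\qquad\|g_\sigma\|_{L^2}^2\lesssim\frac{\eps^4}{\sigma^{1/2}(\eps^2+\sigma)^{5/2}} .
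\]
So $Mg_\sigma\kappa X_d(s+\sigma)$ is a majorant in this range, and larger values of $\sigma$ contribute $o(1)$. We apply \eqref{majUw} and the Cauchy-Schwarz inequality for the measure $X_d(s+\sigma)d\sigma$. With integrals over $\R^2\times[\frac12,2]$, we obtain
\begin{equation}\label{L2}
\begin{gathered}
\iint\sup_t|w^\flat|^2\lesssim M^2,\qquad\iint\sup_t|U^\flat|^2\lesssim\eps^2M^2,\\
\iint(|y|+|s-1|)\sup_t|w^\flat|^2\lesssim\eps M^2 .
\end{gathered}
\end{equation}
The first inequality proves (i). The same majorant gives $\|1_{\{s\le1/2\}}L^\flat\|_{2,\zeta}\lesssim\eps^2M$.

\noindent\textbf{(ii)} By Lemma \ref{bil} (iii), the part of $L^\flat\otimes L^\flat$ in $\{s\le1/2\}$ contributes $O(\eps^4M^2)$. The part in $\{s>2\}$ contributes $o(1)$, because of the weight $\zeta$.

For the remaining part, Lemma \ref{gauss} (i) allows us to suppose that $\frac14\le\sigma\le3$, where the heat kernel in $y$ is smooth. There we may replace $\cD$ and $\cD_2$ by $(2s_\sigma)^{-1/2}$ and $(2s_\sigma)^{-1}$, with an error $o(1)$, and apply Lemma \ref{gauss} (iii). By \eqref{L2}, the terms containing $U^\flat$ contribute $O(\eps M^2)$. The term $\cD_2((w^\flat)^2)$ contributes
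\[
\int_{1/2}^2\int_{\R^2}\frac{-G''_{s'-s}(y_1)\,G_{s'-s}(y_2)}{2s'}\int_0^{s'-s}w^\flat(y,s',t-\tau)^2\,d\tau\,dy\,ds'+o(1).
\]
We have $-G_1''(0)G_1(0)/2=1/16\pi$. By \eqref{L2}, this expression is $q(t)+O(\eps M^2)$.

\noindent\textbf{(iii)} Let $X=1-s\in[\eps^2,2\eps^2]$ and $t'\in[t-1,t]$. From \eqref{Usig}, Lemma \ref{gauss} and \eqref{inc} we get
\[
w^\flat(y,s,t')=\sqrt s\;\Delta_ye^{X\Delta_y}H(y)\int\chi_d(s')\int_0^Xa(s',t'-\tau)\,d\tau\,ds'+o(1).
\]
Hence $|w^\flat|\ge\frac12mX|\Delta_ye^{X\Delta_y}H|-o(1)$. By scaling, the quantity
\[
\int_{\eps^2}^{2\eps^2}\int_{|y|\le\eps}X^2\,|\Delta_ye^{X\Delta_y}H|^2\,dy\,dX
\]
depends only on $(c_1,c_2,c_3)$. It is positive, by the analyticity and the injectivity of the heat flow. By compactness it is bounded below on $\{\max|c_i|=1\}$.
\end{proof}

We now fix $M\ge10$ such that $c_0M^2/4>M+2$.

\section{The nonlinear problem with friction}\label{chain}
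\subsection{Statement of the result}
Let $r_j=\lambda^{-j}$ and $\cA_j(x)=r_j^{-1}\cA(x/r_j)$. The field $r_ju(r_jx,r_j^2t)$ is called $u$ \emph{in the units of stage $j$}. We denote by $\phi_j$ its scalar product with $\mathbf k$ on $P$. For $j\ge1$, let $A_j(t)$ be $|\phi_j|_P$, computed over the original time interval $[0,t]$. We put
\[
A_0=1,\qquad B_k=\sum_{i=0}^k\lambda^{i-k}A_i .
\]

We next define the initial data. Let $\Psi\in C_c^\infty(\R^2)$ be odd in $y_1$ and in $y_2$, vanish near the axes, and be nonnegative and nonzero in the first quadrant. Then $\partial_1\partial_2e^{t\Delta}\Psi(0)>0$ for $t>0$. Let $0\le\chi_0\in C_c^\infty(\frac12,2)$ with $\chi_0(1)=1$. We put
\[
u^0=M'R^2\chi_0(s)\,(\partial_2\Psi,-\partial_1\Psi,0),\qquad q_0(t)=M'\chi_0(t)\,\partial_1\partial_2e^{t\Delta}\Psi(0),
\]
where $M'\lesssim M$ is chosen so that $q_0(1)=2M$. By Lemma \ref{gauss}, $\|e^{t\Delta}u^0\|_2\lesssim MR^2$ on $[0,1]$.

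\begin{prop}\label{core}
The parameters can be chosen so that the following holds for all large $N$. Let $J\ge1$ and $t_1\le1$. Let $u$ be a bounded, continuous, symmetric field on $\R^n\times[0,t_1]$ such that
\begin{equation}\label{mild}
u=e^{t\Delta}u^0+\cB(u,u)-2\sum_{j=1}^J\cS(\cA_ju\,\cH)+\cE,\qquad\|\cE\|_2\le\frac1N,
\end{equation}
and suppose that $A_j(t_1)\le M$ for $1\le j\le J$. Then:

\noindent\textbf{(i)} $|u|\le1/(2\rho)$ and $|u|\le C_R\sum_{j=0}^JA_j(t_1)/r_j$.

\noindent\textbf{(ii)} $t_1<1$, and $A_j(t_1)<M$ for $1\le j<J$.

\noindent\textbf{(iii)} If $B_k(t_1)\le\lambda^{-8}$ for some $k$, then $A_j(t_1)\le\lambda^{-4-9(j-k)/8}$ for $k<j\le J$.
\end{prop}

The rest of this section is devoted to the proof. No constant depends on $J$.

\subsection{Decomposition into stages}
We define fields $u_0,\dots,u_J$ successively by
\[
u_0=e^{t\Delta}u^0+\cE+\cB(u_0,u_0),\qquad u_j=L[\phi_j]+\cB(u_j,\,u_j+2u_{<j}).
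\]
Here $u_{<j}=\sum_{i<j}u_i$, and the equation for $u_j$ is written in the units of stage $j$. Norms of $u_j$ and $u_{<j}$ are computed in those units.

In the units of stage $j$, the weight of $u_i$ for $i<j$ is at most $\varrho/(\varrho^2+\rho^2)$, with $\varrho=\lambda^{j-i}$. The factors $Q$ and $\theta$ and the H\"older bound can only improve under this dilation. Hence
\[
\|u_{<j}\|_1\lesssim\max_{i<j}\|u_i\|_2,\qquad\|u_{<j}\|_0\lesssim\sum_{i<j}\lambda^{i-j}\|u_i\|_2 .
\]
For $R$ small, Lemma \ref{bil} (i), Lemma \ref{lin} (i) and the contraction principle therefore give solutions with
\begin{equation}\label{uj}
\|u_0\|_2\lesssim MR^2,\qquad\|u_j\|_{2,\zeta}\le C_\eps RA_j,\qquad\|u_j\|_0+\|u_{<j}\|_0\le C_\eps RB_j .
\end{equation}
The sum $\sum u_j$ is bounded, and it solves the same integral equation as $u$, with the same wall forces. By uniqueness of bounded solutions, $u=\sum_{j=0}^Ju_j$.

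We have $N^{-1/2}Q=o(1)$ and $\sum_jr_j/(r_j^2+\rho^2)\lesssim1/\rho$. So \eqref{uj} proves Proposition \ref{core} (i).

\subsection{From one stage to the next}
Suppose that, for $1\le i\le j$, we are given decompositions
\begin{equation}\label{dec}
\phi_i=a_*a_i(s,t)\,y_1+\psi_i,\qquad\alpha_i=\sup|a_i|,\qquad\beta_i=|\psi_i|_P .
\end{equation}
Notice that $|A_i-\alpha_i|\le\beta_i$. We put $\alpha_0=0$ and $\beta_0=1$.

\begin{lemma}\label{step}
For $0\le j<J$, the function $\phi_{j+1}$ has a decomposition \eqref{dec} with
\begin{align*}
\alpha_{j+1}&\le C_R\sum_{i\le j}\lambda^{-3(j-i)/2}\big(\lambda^{-2}\alpha_i+\beta_i+A_iB_i\big)+o(1)\Sigma_j,\\
\beta_{j+1}&\le C_R\sum_{i\le j}\lambda^{-3(j-i)/2}\big(\lambda^{-4}\alpha_i+\lambda^{-2}\beta_i+\lambda^{-1/4}A_iB_i\big)+o(1)\Sigma_j,
\end{align*}
where $\Sigma_j=\sum_{i=0}^J\lambda^{-5|i-j|/4}A_i$.
\end{lemma}
\begin{proof}
We work on $P$, in the units of stage $j+1$. Let $\phi^1$ be the first component of $\sum_{i\le j}u_i$. By \eqref{uj} and oddness, its $C^{1/4}$ norm in $y_1$ is at most $C_R\Sigma_j$.

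Apart from $\phi^1$ and $\mathbf k\cdot L[\phi_{j+1}]$, the function $\phi_{j+1}$ contains three kinds of terms.
\begin{itemize}
\item The terms $N^{-1/2}w$ of the stages $i\le j$. They are $o(1)\Sigma_j$, by the factor $(\sqrt s/\jr)^{1/4}$ in $Q$.
\item The nonlinear part of $u_{j+1}$. It is $o(1)A_{j+1}$, by Lemma \ref{bil} (ii).
\item The stages $i>j+1$. They are $o(1)\Sigma_j$, by the weight $\zeta$.
\end{itemize}
So Lemma \ref{lin} (iii) gives $|\phi_{j+1}-\phi^1|_P\le o(1)\Sigma_j$.

In the units of stage $i\le j$, the ring lies in $\{|y_1|\le\ell,\ s\le2\ell^2\}$ with $\ell=\lambda^{i-j-1}$. Let $S^{(i)}$ be the strain $S_\ell$ of $u_i$. For $i=0$, we take the exact derivative $\partial_1U_1|_{y=0}$ for the term $e^{t\Delta}u^0$, and we leave $\cE$ in the remainder. We define
\begin{equation}\label{adef}
a_{j+1}=R^{-2}\sum_{i\le j}\lambda^{-2(j-i)}S^{(i)},
\end{equation}
all terms being evaluated at the same physical point and time. A remainder of size $K\ell$ in the units of stage $i$ contributes $C_R\lambda^{-2(j-i)}K$ to $\beta_{j+1}$. We conclude by Lemma \ref{lin} (ii), Lemma \ref{bil} (iii) and \eqref{uj}. The term $e^{t\Delta}u^0$ has remainder $O(MR^2\ell^3)$, and $\cE$ is $O(N^{-1}\ell^{1/4})$ on the ring, so that it contributes $o(1)\lambda^{-5j/4}$.
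\end{proof}

\subsection{The threshold}
\begin{proof}[Proof of Proposition \ref{core} (ii)]
We use the decompositions produced successively by Lemma \ref{step}. By induction,
\[
\beta_j\le C_R\lambda^{-1/4},\qquad\alpha_j\le M+1\qquad(j\ge1).
\]
For $j\ge1$, let $L^\flat_j$ and $q_j$ be defined from $a_j$ as in \eqref{q}. We claim that
\begin{equation}\label{aq}
|a_{j+1}(s,\lambda^2t)-q_j(t)|\le1/2,\qquad0\le j<J,
\end{equation}
where $t$ is the time in the units of stage $j$.

For $j=0$, Lemma \ref{gauss} (i) shows that the strain of $e^{t\Delta}u^0$ is $R^2(q_0(t)+O(M\lambda^{-2}))$. The strain of $\cB(u_0,u_0)$ is $O(M^2R^4)$.

For $j\ge1$, the terms $i<j$ in \eqref{adef} are at most $C_R\lambda^{-3/2}$. The contribution of $L[\phi_j]$ is at most $C_R\lambda^{-1/4}$, by Lemma \ref{lin} (ii). Moreover,
\[
\|u_j-RL_j^\flat\|_{2,\zeta}\le C_\eps R^2+C_R\lambda^{-1/4},\qquad\|u_{<j}\|_0\le C_R/\lambda .
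\]
By Lemma \ref{bil} (iii) and Lemma \ref{rect} (ii), the left side of \eqref{aq} is therefore
\[
\lesssim\eps M^2+C_\eps R+C_R\lambda^{-1/4}.
\]
Choosing $\eps$, $R$ and $\lambda$ in this order, we obtain \eqref{aq} and also $\beta_j\le1/2$.

If $t_1=1$, then \eqref{aq} gives $A_1\ge q_0(1)-1>M$, which is excluded. Now suppose that $A_j(t_1)=M$ with $1\le j<J$. Then $|a_j|\ge M-1$ at some point and some time $t$. Since $q_{j-1}\ge0$, we get $q_{j-1}(t/\lambda^2)\ge M-2$.

The function $q_{j-1}$ vanishes for negative times and has Lipschitz constant $\lesssim M^2$. For large $\lambda$, \eqref{aq} thus gives $t\ge2$, and $a_j\ge M/2$ on the whole ring at all times in $[t-2,t]$. By Lemma \ref{rect} (iii) and \eqref{aq},
\[
A_{j+1}(t_1)\ge q_j(t)-1\ge c_0M^2/4-1>M,
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core} (iii)]
Put $\mu_j=\lambda^{-4-9(j-k)/8}$. The functions $A_j$ are continuous and vanish at $t=0$. It is therefore enough to prove the estimate on an interval where $A_j\le2\mu_j$ for all $j>k$. On such an interval $B_j\lesssim\lambda^{-4}$ for $j\ge k$.

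For $1\le i\le k$ we take the trivial decomposition $a_i=0$. For $i>k$ we use Lemma \ref{step}. The numbers $m_i=\alpha_i+\lambda^{3/2}\beta_i\ge A_i$ satisfy, for $j\ge k$,
\[
m_{j+1}\le C_R\sum_{i\le j}\lambda^{-3(j-i)/2}\big(\lambda^{-3/2}m_i+\lambda^{3/2}A_iB_i\big)+o(1)\Sigma_j .
\]
For $i\le k$ we have $A_i\le\lambda^{k-i-8}$ and $B_i\lesssim M$. These terms contribute at most $C_R\lambda^{-13/2-3(j-k)/2}$. If $m_i\le\mu_i$ for $k<i\le j$, these indices contribute at most $C_R\lambda^{-3/2}\mu_j=C_R\lambda^{-3/8}\mu_{j+1}$. Finally, $\Sigma_j\le C_\lambda\mu_{j+1}$. For large $\lambda$ and $N$ we get $m_{j+1}\le\mu_{j+1}$, and we conclude by induction.
\end{proof}

\section{The corrugated wall}\label{ribs}
From now on $N$ is fixed and constants may depend on it. In this section $j$ is fixed too. We write $x'=(y_1,z)$.

On the two components of the support of $\cA_j$ that correspond to $c_i$, let $k(x')=|y_1|+\sgn(c_i)|z|$. Then $\nabla k=\pm\mathbf k$ and $|\nabla k|^2=2$. By the choice of $h$ and $\chi_d$, there is a smooth, compactly supported function $b(x')$ such that
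\[
\cA_j=\sqrt2\,b^2\,\nabla k\otimes\nabla k .
\]
For an integer $m$ and $\delta>0$ we put
\[
\Theta(\vartheta)=\sum_l\Theta_l\cos l\vartheta=m^{-1/2}\sum_{i=1}^m2^{-3i/2}\cos(2^i\vartheta),\qquad\eta_j=\delta^{3/2}\,b\;\Theta(k/\delta).
\]
Then $\sum_ll^3\Theta_l^2=1$, whereas $\|\Theta\|_{C^{1,1/2}}\lesssim m^{-1/2}$. Consequently
\begin{equation}\label{holder}
\|\eta_j\|_{C^{1,1/2}}\le C_jm^{-1/2}+C_{j,m}\delta^{1/2}.
\end{equation}

Let $\mathcal O=\{|y|<r_j,\ \frac12<s/r_j^2<2\}$. We consider domains that are equal to $\{y_2>\eta_j\}$ in $\mathcal O$. Let $\chi_1\in C_c^\infty(-1,1)$ be equal to $1$ near $0$, and let $\Phi(x)=x+\eta_j(x')\chi_1(y_2/\delta)e_2$. The Piola transform
\[
(\mathcal Tv)\circ\Phi=(\det\nabla\Phi)^{-1}(\nabla\Phi)\,v
\]
preserves the divergence condition and the tangency to the wall. We put $\bar u=\mathcal T^{-1}u$, extended by reflection.

\begin{prop}\label{homog}
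Let $j$, $m$, $K$ and $\eps'>0$ be given. For all small $\delta$ the following holds. Let $u$ be a smooth symmetric solution of \eqref{ns}, \eqref{slip} in such a domain, on a time interval $[0,t_1]\subset[0,1]$. Suppose that, at every time,
\[
\|u\|_{L^\infty(\mathcal O)}+\|\nabla u\|_{L^2(\mathcal O)}+\|\partial_tu\|_{L^2(\mathcal O)}\le K .
\]
Then $\bar u$ is bounded in $C^{1/2}$ on compact subsets of $\mathcal O$, by a constant independent of $\delta$, $u$ and $t$. Moreover, in $\mathcal O$,
\[
\partial_t\bar u-\Delta\bar u+\dv(\bar u\otimes\bar u)+\nabla\bar\pi=-2\cA_j\bar u\,\cH+E_j,
\]
where $E_j$ is compactly supported in $\mathcal O$ and $\|\cS E_j\|_2\le\eps'$.
\end{prop}
\begin{proof}
Here the constants may depend on $j$, $m$ and $K$, but not on $\delta$.

\noindent\textbf{(i)} \emph{The H\"older estimate.} We have $\nabla\Phi-I=O(\delta^{1/2})$ and $\nabla^2\Phi=O(\delta^{-1/2})$. Both are supported in the layer $\mathcal L=\{|y_2|\le\delta,\ x'\in\operatorname{supp}b\}$. Testing \eqref{weak} with $\mathcal Tv$, we obtain
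\begin{gather*}
\partial_t\bar u-\Delta\bar u+\dv(\bar u\otimes\bar u)+\nabla\bar\pi=\dv F+g,\\
|F|\lesssim(\delta^{1/2}|\nabla\bar u|+\delta^{-1/2})1_{\mathcal L},\qquad|g|\lesssim(\delta^{-1/2}|\nabla\bar u|+\delta^{-1}+|\partial_t\bar u|)1_{\mathcal L}.
\end{gather*}
Fix a time and a small ball $B_r\subset\mathcal O$, and let $I(r)=\int_{B_r}|\nabla\bar u|^2$. We have $|\mathcal L\cap B_r|\lesssim\delta r^{n-1}$ and
\[
\int_{\mathcal L}|v|^2\lesssim\delta r\int|\nabla v|^2\qquad\text{for }v\in H^1_0(B_r).
\]
Since $|\partial_t\bar u|$ is invariant under $O(N)$, we also have $\int_{B_r}|\partial_t\bar u|^2\lesssim r^{N-1}=r^{n-3}$.

Let $v_0$ be the solution of the homogeneous stationary Stokes problem in $B_r$ with boundary value $\bar u$. The preceding bounds give
\[
\int_{B_r}|\nabla(\bar u-v_0)|^2\lesssim(\delta+r)I(r)+r^{n-1}.
\]
By the interior estimate for $v_0$, it follows that
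\[
I(\vartheta r)\lesssim(\vartheta^n+\delta+r)I(r)+r^{n-1}\qquad(0<\vartheta<1).
\]
The standard iteration \cite[Chapter III]{Giaquinta} gives $I(r)\lesssim r^{n-1}$ for small $\delta$. Morrey's lemma gives the $C^{1/2}$ bound.

\noindent\textbf{(ii)} \emph{Reduction to weak convergence.} Let $E_j=\dv F+g+2\cA_j\bar u\,\cH$. By (i),
\[
\int_{B_r}|F|\lesssim r^{n-1/2},\qquad\int_{B_r}|g|+\int_{B_r}|\cA_j\bar u|\,d\cH\lesssim r^{n-3/2}.
\]
The derivatives of order $i$ of the kernel of $\mathbb Pe^{\tau\Delta}$ are bounded by $C(|x|+\sqrt\tau)^{-n-i}$. Hence, for $\tau\le1$,
\[
|\nabla^i\mathbb Pe^{\tau\Delta}E_j|\lesssim\tau^{-3/4-i/2}(1+|x|)^{-n},\qquad i=0,1 .
\]
The resulting $C^{1/4}$ bound, $\tau^{-7/8}$, is integrable. The $z$ component of a symmetric field vanishes on $z=0$, so the norm $\|\cdot\|_2$ is controlled by the local $C^{1/4}$ norm with weight $(1+|x|)^3$.

By interpolation and dominated convergence, it now suffices to prove that $\langle E_j,v\rangle\to0$ as $\delta\to0$, uniformly in $u$ and $t$. Here $v$ is any smooth divergence free field that is symmetric with respect to $\{y_2=0\}$. We argue along a sequence. By (i), we may suppose that $\bar u$ and $u$ converge to a common limit $u_\infty$, locally uniformly in $\mathcal O$ and weakly in $H^1$.

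\noindent\textbf{(iii)} \emph{The test functions.} With $\vartheta=k/\delta$ and $Y=y_2/\delta$, let
\begin{align*}
W&=\sum_l\Theta_l\,l\,e^{-\sqrt2\,lY}\Big[\,lY\cos l\vartheta\;\nabla k-(1+\sqrt2\,lY)\sin l\vartheta\;e_2\Big],\\
p&=-2\sqrt2\sum_l\Theta_l\,l^2e^{-\sqrt2\,lY}\sin l\vartheta .
\end{align*}
For the gradient $\nabla k\,\partial_\vartheta+e_2\partial_Y$, with $\nabla k$ frozen, this pair solves the homogeneous Stokes system. Its stress $\mathbb T=2\D W-pI$ satisfies
\begin{equation}\label{cell}
\partial_\vartheta\mathbb T\,\nabla k+\partial_Y\mathbb T\,e_2=0 .
\end{equation}
On $Y=0$ we have
\[
W=\Theta'e_2,\qquad\mathbb Te_2=2\sqrt2\sum_l\Theta_l\,l^2\sin l\vartheta\;e_2 .
\]

Let $b_v=b\,v(x',0)\cdot\nabla k$. Consider $v+\delta^{1/2}b_vW$, with the exponentially small tail cut off inside $\mathcal O$. On the corrugated wall its normal component is $O(\delta)$, with gradient $O(1)$. We remove this component in a layer of thickness $\delta$, at a cost $O(\delta^{1/2})$ in $H^1$. The divergence is then $O(\delta^{1/2})$ in $L^2$, and we remove it by Bogovskii's operator \cite[Chapter III]{Galdi}.

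We obtain divergence free tangent fields
\[
v^\delta=v+\delta^{1/2}b_vW+v^\delta_{\rm rem},\qquad\|v^\delta_{\rm rem}\|_{H^1}\to0,
\]
such that $v^\delta-\mathcal Tv$ is compactly supported in $\mathcal O$. They converge to $v$ strongly in $L^2$ and weakly in $H^1$.

\noindent\textbf{(iv)} \emph{Passage to the limit.} On the upper half of $\mathcal O$, the quantity $\frac12\langle E_j,v\rangle$ is the difference of two expressions. The first is the flat weak form with friction, evaluated at $(\bar u,v)$. The second is the form \eqref{weak}, evaluated at $(u,\mathcal Tv)$. Since $u$ is a solution, we may replace $\mathcal Tv$ by $v^\delta$.

The difference of the inertial terms tends to zero, and so does the difference of the terms $2\int\D u:\D v$. It remains to show that
\begin{equation}\label{limit}
2\int\D u:\D(\delta^{1/2}b_vW)\longrightarrow\int_{\{y_2=0\}}\cA_ju_\infty\cdot v\,dx' .
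\end{equation}
Since $\dv u=0$, the left side is $\delta^{-1/2}\int b_v\nabla u:\mathbb T+O(\delta)$. We integrate by parts. By \eqref{cell} the interior term is $O(\delta^{1/2})$. The boundary term is
\[
\delta^{-1/2}\int b_v\,u\cdot\mathbb T(\vartheta,\eta_j/\delta)\,(\nabla\eta_j-e_2)\,dx' .
\]
We expand $\mathbb T$ at $Y=0$, and we use \eqref{cell} and the boundary condition $u_2=u\cdot\nabla\eta_j$. Up to $O(\delta^{1/2})$, the boundary term equals
\[
\int b_vb\,\Big[-(u\cdot\nabla k)\,\Theta'\,\mathbb T_{22}+u\cdot\partial_\vartheta\big(\Theta\,\mathbb T\nabla k\big)\Big]_{Y=0}dx' .
\]
The mean in $\vartheta$ of $-\Theta'\mathbb T_{22}$ is $\sqrt2\sum l^3\Theta_l^2=\sqrt2$, and the second term has mean zero. As $u$ converges uniformly, \eqref{limit} follows.
\end{proof}

\section{The time dependent Navier-Stokes problem}\label{final}
\subsection{The approximate problems}
We recall the maximal regularity theorem \cite{Shimada,BKP}. Let $D$ be a smooth bounded domain of $\R^n$, let $1<m,q<\infty$ and $t_1\le1$. The Stokes problem on $D$ with the condition \eqref{slip}, zero initial data and force $f$ has a unique solution. Its norms $\|\partial_tv\|$, $\|\nabla^iv\|$ ($i\le2$) and $\|\nabla\pi\|$ in $L^m(0,t_1;L^q(D))$ are at most $C(D,m,q)\|f\|$. As usual, it follows that \eqref{ns}, \eqref{slip} has a unique smooth local solution for data in $C_c^\infty(D)$, and that this solution continues as long as it is bounded.

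We dilate $\Omega_0$ by a large factor $\Lambda$. After a first dilation, we may suppose that $\Omega_0\cap B(0,4)$ is a half ball. Let $\Omega_J$ be obtained from $\Lambda\Omega_0$ by replacing the flat wall by the graph of $\sum_{j=1}^J\eta_j$. The parameters $\Lambda$, $m_j$ and $\delta_j$ are chosen below, independently of $J$. We always suppose that the slope of the graph is less than a small absolute constant.

The domain $\Omega_J$ is smooth. Let $u^J$ be the solution in $\Omega_J$ with the data $u^0$ of Section \ref{chain}. It is symmetric by uniqueness. Let $\bar u^J$ be the field obtained by flattening all the corrugations, and let $A_j^J$, $B_k^J$ be computed from $\bar u^J$. We denote by $T_J$ the supremum of the times $t\le1$ up to which $u^J$ exists and
\begin{equation}\label{boot}
|\bar u^J|\le1/\rho,\qquad A^J_j\le M\quad(1\le j\le J).
\end{equation}
For small $\delta_j$, \eqref{boot} implies $|u^J|\le2/\rho$.

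\begin{lemma}\label{energy}
On $[0,T_J)$ we have $\|\partial_tu^J\|_{L^2}+\|u^J\|_{H^1}\le K$, where $K$ is independent of $J$, of $\Lambda$ and of the corrugations.
\end{lemma}
\begin{proof}
The field $v=\partial_tu^J$ satisfies
\[
\frac12\frac d{dt}\|v\|_{L^2}^2+2\|\D v\|_{L^2}^2=2\int u^J\cdot(\D v)v\le4\|v/\rho\|_{L^2}\|\D v\|_{L^2}.
\]
On a half space, Korn's inequality holds with a constant independent of the dimension, by Nitsche's reflection \cite{Nitsche}. Hardy's inequality holds there with the constant $2/N$. By a vertical shear, both remain true, up to absolute factors, above a graph of small slope. We have $\rho^2\ge|x|^2/2N$. After a cut-off near the origin we therefore get
\[
\|v/\rho\|_{L^2}^2\le CN^{-1}\|\D v\|_{L^2}^2+C_N\|v\|_{L^2}^2,
\]
with $C$ absolute.

As $N$ is large, Gronwall's lemma bounds $\|v\|_{L^2}$ in terms of $\|\Delta u^0-u^0\cdot\nabla u^0\|_{L^2}$. The $H^1$ bound follows from the identity $2\|\D u^J\|_{L^2}^2=-\int v\cdot u^J$ and from Korn's inequality.
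\end{proof}

\begin{lemma}\label{outer}
Let $u'(x,t)=\Lambda u^J(\Lambda x,\Lambda^2t)$, with pressure $\pi'$ suitably normalized, and let $m,q<\infty$. On $\Omega_0\cap\{|x|>1/2\}$ and for $t<T_J/\Lambda^2$, the norms of $\partial_tu'$, $\nabla^iu'$ ($i\le2$), $\pi'$ and $\nabla\pi'$ in $L^m_tL^q_x$ are at most $C\Lambda^{3-n/2}$.
\end{lemma}
\begin{proof}
For large $\Lambda$, the data and the corrugations lie in $\{|x|<1/8\}$. Outside this ball $u'$ is bounded independently of $\Lambda$. By Lemma \ref{energy}, $\partial_tu'$ and $u'$ are $O(\Lambda^{3-n/2})$ in $L^\infty_tL^2$ and $L^\infty_tH^1$ respectively. The equation then gives the same bound for $\pi'$ in $L^\infty_tL^2$.

Let $\varsigma(|x|)$ vanish for $|x|\le1/8$ and be equal to $1$ for $|x|\ge1/2$. Let $\mathfrak B$ be Bogovskii's operator, symmetrized by reflection, on an annulus containing the support of $\nabla\varsigma$. The field $\varsigma u'-\mathfrak B(\nabla\varsigma\cdot u')$ satisfies \eqref{slip} on $\partial\Omega_0$ and has zero initial value. It solves the Stokes problem in $\Omega_0$ with the force
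\[
-\varsigma\,u'\cdot\nabla u'+\pi'\nabla\varsigma-[\Delta,\varsigma]u'-(\partial_t-\Delta)\mathfrak B(\nabla\varsigma\cdot u').
\]
This force is controlled in $L^m_tL^2$, so maximal regularity gives the result for $q=2$.

Suppose that the result holds for some $q$ outside a ball. Then the force associated with a cut-off supported outside this ball is controlled in $L^m_tL^{q'}$ for every finite $q'$ with $1/q'\ge1/q-1/n$. We conclude after finitely many steps, with nested cut-offs.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\textbf{(i)} \emph{Choice of the domain.} We cut off $\bar u^J$ in the annulus $\Lambda<|x|<2\Lambda$, and we correct the divergence by Bogovskii's operator. This gives a compactly supported symmetric field $\tilde u^J$ on $\R^n$, equal to $\bar u^J$ for $|x|\le\Lambda$. It satisfies \eqref{mild} with
\[
\cE=\cS E_{\rm out}+\sum_{j=1}^J\cS E_j .
\]
The force $E_{\rm out}$ is supported in the annulus, and it is estimated by Lemma \ref{outer}. The kernel bounds used in Proposition \ref{homog} give $\|\cS E_{\rm out}\|_2\le C\Lambda^{5-n/2}$.

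We fix $\Lambda$ so large that this is at most $1/2N$. By Lemma \ref{outer}, we can also ensure that $|u^J|\le1/(2\rho)$ for $|x|\ge\Lambda$.

Next we choose $m_j$, and then $\delta_j$, with two requirements. First, by \eqref{holder}, $\|\eta_j\|_{C^{1,1/2}}\le2^{-j}\eps_1$, where $\eps_1>0$ is as small as we please. Second, by Proposition \ref{homog} and Lemma \ref{energy}, $\|\cS E_j\|_2\le2^{-j}/2N$.

Let $\Omega$ be the domain that carries all the corrugations. The supports of the $\eta_j$ accumulate only at the origin. After dilation back to the scale of $\Omega_0$, the domain $\Omega$ satisfies part (i) of the theorem, provided that $\Lambda$ is large and $\eps_1$ is small.

\noindent\textbf{(ii)} \emph{The last ring reaches the threshold.} Proposition \ref{core} applies to $\tilde u^J$ on every $[0,t_1]\subset[0,T_J)$. By its part (i), $u^J$ is bounded on $[0,T_J)$, and it therefore continues beyond $T_J$. Moreover, the first inequality in \eqref{boot} holds with $1/(2\rho)$. We may then take $t_1=T_J$, and part (ii) gives
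\begin{equation}\label{last}
T_J<1,\qquad A_J^J(T_J)=M .
\end{equation}

\noindent\textbf{(iii)} \emph{Passage to the limit.} We extend $u^J$ by $u^J(T_J)$ for later times. Along a subsequence, $T_J\to T_*$. By Lemma \ref{energy}, $u^J$ converges to a field $u$, strongly in $C([0,1];L^2)$ away from the origin. The limit satisfies the bounds of that lemma, and $|u|\le2/\rho\le C/|x|$.

On $(0,T_*)$, the limit satisfies \eqref{weak} for all $v\in V$ that vanish near the origin. Such fields are dense in $V$, by Hardy's inequality and Bogovskii's operator. So \eqref{weak} holds for all $v\in V$.

By the H\"older estimate of Proposition \ref{homog} and the bound on $\partial_tu^J$, the convergence is uniform in space and time on each ring. Hence $A_j^J\to A_j$ and $B_k^J\to B_k$ uniformly, where the limits are computed from $u$ and are continuous and nondecreasing.

\noindent\textbf{(iv)} \emph{The blow-up time.} Consider the set
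\[
\mathcal G=\{t\in[0,T_*];\ B_k(t)<\lambda^{-8}\text{ for some }k\}.
\]
It is a relatively open interval, and it contains $0$ because $B_9(0)=\lambda^{-9}$.

Let $t\in\mathcal G$. For large $J$ we can apply Proposition \ref{core} (iii) at the time $\min(t,T_J)$. This shows that $\sum_jA_j^J/r_j$ is bounded independently of $J$. By Proposition \ref{core} (i), $u$ is bounded on $\Omega\times[0,t]$.

If $T_*\in\mathcal G$, the same argument at the time $T_J$ gives $A_J^J(T_J)\to0$, which contradicts \eqref{last}. Therefore $\mathcal G=[0,T)$ for some $0<T\le T_*$. This proves part (ii) of the theorem. Moreover
\begin{equation}\label{BT}
B_k(T)\ge\lambda^{-8}\qquad\text{for all }k .
\end{equation}

Finally, suppose that $u$ is bounded in $L^p(\Omega)$ on $[0,T)$ for some $p>n$. In the units of stage $k$, the $L^p$ norm of $u$ is then $O(r_k^{1-n/p})$, which tends to zero.

On the other hand, $|\tilde u^J|\le C/|x|$ and $|\cA_j\tilde u^J|\le C/|x|^2$. Formula \eqref{mild} and the kernel bounds thus give a $C^{1/4}$ estimate for $\tilde u^J$ near $P$, in the units of stage $k$, that is uniform in $k$ and $J$. By interpolation $A_k(T)\to0$. Hence $B_k(T)\to0$, which contradicts \eqref{BT}. This proves part (iii). \qed

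\end{document}
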